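\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}

\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\inn}[2]{\langle{#1},{#2}\rangle}

\begin{document}

\title[Quasi-local mass for arbitrary surfaces]{Positivity of quasi-local mass for surfaces of arbitrary genus and curvature}
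\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the Gaussian curvature hypothesis from the theorem of Liu and Yau.
Let $\Si$ be a boundary component, of any genus, of a compact three dimensional
initial data set with the dominant energy condition and untrapped boundary.
For every holomorphic map $\phi$ of $\Si$ onto a strictly convex surface $S\subset\bR^3$ we prove
$\int_\Si|\vH|\,|d\phi|\le\deg\phi\int_SH_0$.
The constant is sharp in every degree, and the Liu--Yau inequality is the case of an isometry.
As a result, the Liu--Yau mass extends to all such boundaries, and it is positive
unless the data are flat and the boundary is connected.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Si$ be a closed spacelike surface in a spacetime, with spacelike mean curvature vector $\vH$.
The mass studied by Liu and Yau \cite{LY} compares $\int_\Si|\vH|$ with the total mean curvature
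of the Weyl embedding of $\Si$ in $\bR^3$. It is therefore defined only for spheres of positive
Gaussian curvature. We construct an extension with the following properties.
\begin{enumerate}
\item It is finite for every genus and every induced metric, and its reference term is built
from that metric and from convex surfaces in $\bR^3$.
\item It equals the Liu--Yau mass when the Gaussian curvature is positive.
\item It is at least $\sqrt{\mathrm{Area}(\Si)/4\pi}$ when $|\vH|=0$.
\item It is nonnegative under the dominant energy condition, and it vanishes only for flat data.
\end{enumerate}

The theorem of \cite{LY} rests on the Riemannian theorem of Shi and Tam \cite{ST}. Both have been
generalized in higher dimensions, by Eichmair, Miao and Wang \cite{EMW} and recently by Chow \cite{Ch}.
In dimension three these generalizations still need a convex reference surface isometric to $\Si$.

Other boundaries have been treated in several ways. Wang and Yau \cite{WY} use a hyperbolic reference for spheres.
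Hijazi, Montiel and Raulot \cite{HM,HMR} obtain $\int|\vH|\le\int H_0^2/|\vH|$ for surfaces with an
isometric spin immersion in $\bR^3$; for convex surfaces this is weaker than the Liu--Yau inequality.
B\"ar \cite{Ba} and Frenck, Hanke and Hirsch \cite{FHH} bound the total mean curvature of a general boundary,
and Raulot \cite{Ra2} bounds $\int|\vH|$, by intrinsic constants which in general are not explicit.
In the Riemannian case one can also take the supremum over all fill-ins as the reference term
\cite{MM,FHH}, so that nonnegativity holds by definition.

We know of no earlier inequality that applies in every genus and contains the sharp inequality of \cite{LY}.
Ours is obtained by letting the reference map be a branched conformal covering. This device is due to
Yang and Yau \cite{YY}, who used it for the first eigenvalue of the Laplacian.

Section \ref{sec:statement} gives the definition and the main results. Section \ref{sec:round} states the
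analytic inequality behind them and proves it for the round sphere. The general proof is in Section \ref{sec:proof}.

\section{The mass of a general surface and its properties}\label{sec:statement}

By a \emph{convex surface} we mean a smooth closed surface $S\subset\bR^3$ with Gaussian curvature $K>0$.
Its second fundamental form is $A$, and $H_0=\tr A>0$.
Let $(\Si,\gamma)$ be a closed connected oriented Riemannian surface. For a nonconstant holomorphic map
$\phi:\Si\to S$, define $|d\phi|$ by $\phi^*\gamma_S=|d\phi|^2\gamma$. Set
\begin{equation}\label{eqn:M}
\cM(\Si)=\inf\Big\{\sum_i\deg\phi_i\int_{S_i}H_0\ :\ \sum_i|d\phi_i|\ge1\text{ on }\Si\Big\},
\end{equation}
where the infimum is over finite families of such maps $\phi_i:\Si\to S_i$ onto convex surfaces.
With Newton's constant equal to one, define
\begin{equation}\label{eqn:E}
E(\Si)=\frac1{8\pi}\Big(\cM(\Si)-\int_\Si|\vH|\Big).
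\end{equation}

We check the properties listed in Section \ref{sec:intro}. Each point of $\Si$ is a regular point of some
meromorphic function. So finitely many maps to large round spheres satisfy the constraint in (\ref{eqn:M}),
which gives (1).

If $\gamma$ has positive curvature, the Weyl embedding shows that $\cM(\Si)\le\int H_0$.
Theorem \ref{thm:main} below, applied to the enclosed convex body, gives the opposite inequality. This is (2).

Minkowski's inequality $\int_SH_0\ge\sqrt{16\pi\mathrm{Area}(S)}$ shows that the $i$-th term in (\ref{eqn:M})
is at least $\sqrt{16\pi}\,\|d\phi_i\|_{L^2}$. The triangle inequality then gives
$\cM(\Si)\ge\sqrt{16\pi\mathrm{Area}(\Si)}$, which is (3).

We turn to (4). Let $(\Om,g,p)$ be a smooth compact connected oriented three dimensional initial data set, and let
\[
\mu=\tfrac12\big(R-|p|^2+(\tr p)^2\big),\qquad J=\di\big(p-(\tr p)g\big).
\]
Let $H$ be the outward mean curvature of $\pa\Om$ and let $P=\tr_{\pa\Om}p$. We assume throughout that
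\begin{equation}\label{eqn:hyp}
\mu\ge|J|\ \text{ on }\Om,\qquad H>|P|\ \text{ on }\pa\Om .
\end{equation}
Thus $|\vH|=\sqrt{H^2-P^2}$. Nothing is assumed about the genus or the intrinsic curvature of any boundary component.

\begin{thm}\label{thm:main}
Assume (\ref{eqn:hyp}). Let $\Si$ be a component of $\pa\Om$, and let $\phi:\Si\to S$ be a nonconstant
holomorphic map onto a convex surface. Then
\begin{equation}\label{eqn:main}
\int_\Si|\vH|\,|d\phi|\le\deg\phi\int_SH_0 .
\end{equation}
Equality holds if and only if $\pa\Om=\Si$, the map $\phi$ is an isometry up to a constant factor, and
$(\Om,g,p)$ is a spacelike graph in $\bR^{3,1}$ over a convex body in $\bR^3$, with zero boundary values.
\end{thm}

\begin{thm}[positivity]\label{thm:positive}
Assume (\ref{eqn:hyp}). Then $E(\Si)\ge0$ for every component $\Si$ of $\pa\Om$. If $E(\Si)=0$, then
$\pa\Om=\Si$ and $(\Om,g,p)$ is a spacelike hypersurface in a flat spacetime.
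\end{thm}

\begin{pro}\label{thm:sharp}
For every convex surface $S$ and every degree $d\ge1$, the constant $d\int_SH_0$ in (\ref{eqn:main})
cannot be lowered, even for domains $\Om\subset\bR^3$ with $p=0$.
\end{pro}

When $\gamma$ is not positively curved, we do not claim that $\cM(\Si)$ is the smallest reference term
for which Theorem \ref{thm:positive} holds.

\section{Matrix weights and the round case}\label{sec:round}

In an oriented orthonormal frame on a surface, write $\na'=\na_1-i\na_2$ and $\na''=\na_1+i\na_2$.
A spin structure is a square root $\cL$ of the canonical bundle. The Dirac operator $D$ on
$\cL\oplus\bar\cL$ is $\na''$ on $\cL$, and its adjoint $-\na'$ on $\bar\cL$. On sections of $\cL^{2k}$,
\begin{equation}\label{eqn:comm}
\na''\na'-\na'\na''=2kK .
\end{equation}
On a sphere $S$ we write $\cL_0\cong\mathcal O(-1)$ for $\cL$. There $\na''$ is invertible on $\cL_0$,
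and we call its inverse $G$.

For a matrix $Z$, let $\|Z\|_1$ be the sum of the singular values and $\|Z\|_2$ the Hilbert--Schmidt norm,
and let $|Z|=(Z^*Z)^{1/2}$. Operator norms carry no subscript.

\begin{thm}\label{thm:matrix}
Let $S$ be a convex surface and let $U,V:S\to GL(d,\bC)$ be continuous. Regard $UGV$ as an operator
from $L^2(\bar\cL_0\otimes\bC^d)$ to $L^2(\cL_0\otimes\bC^d)$. Then
\[
\int_S\|UV\|_1\le\frac d2\,\|UGV\|\int_SH_0 .
\]
\end{thm}

The case $d=1$, $U=V=1$ is an eigenvalue bound of Raulot \cite{Ra1}, who derived it from the construction
of Shi and Tam and a positive mass theorem. Our difficulty is that the weights do not commute.
We use neither of those tools.

Let $z:S\to\bC\cup\{\infty\}$ be conformal, with metric $w^2|dz|^2$. Then $G$ is unitarily equivalent to the
operator on $L^2(\bC)$ with kernel
\begin{equation}\label{eqn:kernel}
\frac{w(z)^{1/2}\,w(z')^{1/2}}{2\pi(z-z')} .
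\end{equation}
In particular, $\|UGV\|$ is unchanged if the metric is multiplied by the square of a positive function $c$
and both $U$ and $V$ are multiplied by $c^{-1/2}$.

\begin{lm}\label{thm:round}
On the unit sphere $S^2$, put $\cU=\int U^*U$ and $\cV=\int VV^*$. Then
\begin{equation}\label{eqn:round}
\|\cU^{1/2}\cV^{1/2}\|\le4\pi\|UGV\|,\qquad \int_{S^2}\|UV\|_1\le4\pi d\,\|UGV\| .
\end{equation}
\end{lm}

\begin{proof}
Here $w=2/(1+|z|^2)$. Let $T$ be $UGV$, realized on $L^2(\bC,\bC^d)$ by (\ref{eqn:kernel}).
For $x,y\in\bC^d$ put $a=w^{3/2}Ux$ and $b=w^{3/2}V^*y$. Then
\[
\inn{Tb}{\bar za}-\inn{T(zb)}{a}=\frac1{2\pi}\,x^*\cU\cV y .
\]
Also $\|a\|_{L^2}^2+\|\bar za\|_{L^2}^2=2x^*\cU x$ and $\|b\|_{L^2}^2+\|zb\|_{L^2}^2=2y^*\cV y$.
The first inequality follows from the Cauchy--Schwarz inequality.

Replacing $(U,V)$ by $(UC,C^{-1}V)$, with $C$ a constant matrix, changes neither $UV$ nor $UGV$.
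Choose $C$ so that $CC^*$ is the positive solution $Y$ of $Y\cU Y=\cV$. The new pair has $\cU=\cV$;
we call such a pair \emph{balanced}. For it,
$\int\|UV\|_1\le\frac12(\tr\cU+\tr\cV)\le4\pi d\,\|UGV\|$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Outline of proof}

Jang's equation turns (\ref{eqn:hyp}) into a spectral gap for the Dirac operator of $\Si$, weighted by $|\vH|$.
Pushing spinors forward by $\phi$ turns the gap into a bound on $\|UGV\|$ for $d\times d$ weights on $S$,
where $d=\deg\phi$. So (\ref{eqn:main}) follows from Theorem \ref{thm:matrix}.

To prove Theorem \ref{thm:matrix}, we move $S$ by inverse mean curvature flow and show that the best constant
grows at least as fast as $\frac d2\int H_0$. Lemma \ref{thm:round} controls that constant at large times.
We have no strong compactness for maximizing weights. Instead we show that an operator valued $1$-form,
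built from their singular vectors, converges. Its limit satisfies a Gauss inequality and a Codazzi equation,
and these give the growth rate.

This $1$-form is a matrix version of the spinor representation of surfaces \cite{Fr}.
The idea that extremal eigenvalue problems produce immersions goes back to Nadirashvili \cite{Na},
and Ekeland's principle has been used in such problems by Petrides \cite{Pe}.

\subsection{Jang's equation and the boundary Dirac operator}

Fix a spin structure on $\Om$ and give $\Si$ the induced one. For a smooth function $h>0$ on $\Si$, let $\ell(h)$
be the least $\ell\ge0$ for which $D\varphi=\ell h\varphi$ has a nonzero solution.
The operator $h^{-1}D$ is self-adjoint on $L^2(h\,dA)$ and has symmetric spectrum. Hence
\begin{equation}\label{eqn:gap}
\ell(h)^2\int_\Si h|s|^2\le\int_\Si h^{-1}|\na''s|^2\qquad\text{for }s\in C^\infty(\Si,\cL).
\end{equation}

The next estimate goes back to \cite{HM,HMR}. We give a proof which allows horizons inside $\Om$,
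using a potential taken from \cite[Lemma 2.2]{Ch}.

\begin{pro}\label{thm:gap}
Assume (\ref{eqn:hyp}) and let $h=\frac12|\vH|$. Then $\ell(h)\ge1$. If $\ell(h)=1$, then $\pa\Om=\Si$,
every solution of $D\varphi=h\varphi$ has constant length, and $(\Om,g,p)$ is a spacelike hypersurface in a flat spacetime.
\end{pro}

\begin{proof}
For a function $u$ on $\Om$, put $W=\sqrt{1+|du|^2}$, $\bar g=g+du^2$ and $k=\na^2u/W$.
We use three known facts about the problem
\[
\tr_{\bar g}(k-p)=\tau u,\qquad u|_{\pa\Om}=0 .
\]
\begin{enumerate}
\item[(a)] Since $H>|P|$, it has a smooth solution for small $\tau>0$ \cite[Lemma 2.2]{Ei}.
\item[(b)] Along a sequence $\tau\to0$, the solutions converge smoothly on compact subsets of a relatively
open set containing $\pa\Om$. The absolute value of the limit tends to infinity at the frontier of this set.
See \cite[Proposition 4]{SY} and \cite{AEM}, and \cite[Proposition 2.1]{Ch} for the estimates at $\pa\Om$.
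\item[(c)] Let $X$ be the $\bar g$-dual of $(k-p)(\na u/W,\cdot)$. With $\mu\ge|J|$, the Schoen--Yau identity
in the form \cite[Identity 9]{BK} and the boundary computation of \cite{LY} give
\[
\bar R+2\di_{\bar g}X-2|X|_{\bar g}^2\ge|k-p|_{\bar g}^2-2\tau|u||\tr_gp|,\qquad
\bar H-\inn X{\bar\nu}\ge|\vH| .
\]
\end{enumerate}

We now compute in the metric $\bar g$, which agrees with $g$ on $T\pa\Om$. Let $C=1+\sup|\tr_gp|$, and define $v>0$ by
$v^2=C(\tau\sqrt{1+u^2}+\tau^{2/3})$. Since $|du|_{\bar g}\le1$, we have $|dv|\le\frac12\sqrt C\,\tau^{2/3}$. Therefore
\[
v^2-|dv|\ge\tfrac12\tau|u||\tr_gp| .
\]
On $\pa\Om$ we have $h-v\ge\theta h$, with constants $\theta=\theta(\tau)\to1$.

Let $\bar D$ be the Dirac operator of $\bar g$, and suppose that $\bar D\psi=\pm iv\psi$.
The function $2\re\inn{\bar D\psi}{i\psi}$ is the divergence of a vector field of length at most $|\psi|^2$.
Expanding $\int|\bar D\psi\mp iv\psi|^2=0$ therefore gives
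\[
\int_\Om|\bar D\psi|^2+(v^2-|dv|)|\psi|^2\le\int_{\pa\Om}v|\psi|^2 .
\]
Insert the Lichnerowicz formula and (c), and integrate $\di X$ by parts. Since
$|X||\psi||\na\psi|\le\frac12|\na\psi|^2+\frac12|X|^2|\psi|^2$, we obtain
\begin{equation}\label{eqn:witten}
\int_\Om\tfrac12|\na\psi|^2+\tfrac14|k-p|^2|\psi|^2\le\int_{\pa\Om}\inn{D\psi}\psi-\theta h|\psi|^2 .
\end{equation}

Write $\psi|_{\pa\Om}=\psi_++\psi_-$ according to $\cL\oplus\bar\cL$. The conditions $\psi_+=0$ and $\psi_-=0$
are elliptic and adjoint to each other \cite{BB}. Under either one, (\ref{eqn:witten}) makes $\psi$ parallel and zero
on $\pa\Om$, so $\psi=0$. Thus $\bar D\psi=iv\psi$ can be solved with any smooth prescribed $\psi_+$.

Suppose $D\varphi=\ell h\varphi$ on $\Si$ with $\ell=\ell(h)$, and extend $\varphi$ by zero to $\pa\Om$.
We may assume $\|\varphi_+\|=\|\varphi_-\|=1$ in $L^2(h\,dA)$. Indeed, the two norms are equal if $\ell>0$,
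and if $\ell=0$ the kernels on $\cL$ and $\bar\cL$ are conjugate.
Take $\psi_+=\varphi_+$. The right side of (\ref{eqn:witten}) is then
\[
2\ell\re\inn{\varphi_-}{\psi_-}_{L^2(h\,dA)}-\theta(1+\|\psi_-\|^2)
=\frac{\ell^2}\theta-\theta-\theta\Big\|\psi_--\frac\ell\theta\varphi_-\Big\|^2 .
\]
Hence $\ell\ge\theta$, and letting $\tau\to0$ gives $\ell\ge1$.

Now let $\ell=1$. As $\tau\to0$, the left side of (\ref{eqn:witten}) tends to zero and $\psi\to\varphi$ in $L^2(\pa\Om)$.
Let $\Om'$ be the component containing $\Si$ of the open set in (b). In the limit, $\Om'$ carries a nonzero
$\bar g$-parallel spinor with boundary value $\varphi$, and $k=p$ on $\Om'$.

The equation $\na^2u=Wp$ gives $|dW|_g\le|p|_gW$. So $u$ is bounded along every path in $\Om'$ of finite $g$-length,
and (b) forces $\Om'=\Om$. It follows that $|\varphi|$ is a nonzero constant on $\pa\Om$, so $\pa\Om=\Si$.
A three dimensional metric with a parallel spinor is flat. Finally, $g=\bar g-du^2$ and $p=\na^2u/W$ are the
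fundamental forms of the graph of $u$ in $(\Om\times\bR,\bar g-dt^2)$.
\end{proof}

\subsection{Pushing forward to the convex surface}

\begin{pro}\label{thm:cover}
Theorem \ref{thm:matrix} implies the following. For every spin structure on $\Si$, every smooth $h>0$ and every
holomorphic map $\phi:\Si\to S$ of degree $d\ge1$ onto a convex surface,
\[
\ell(h)\int_\Si h\,|d\phi|\le\frac d2\int_SH_0 .
\]
\end{pro}

\begin{proof}
We may assume $\ell(h)>0$, so that $H^0(\Si,\cL)=0$. By the Riemann--Roch theorem,
$\cL\otimes\phi^*\cL_0^{-1}$ has $d$ linearly independent holomorphic sections $s_1,\dots,s_d$.
Let $y$ be a regular value of $\phi$, with preimages $x_1,\dots,x_d$. A holomorphic section vanishing at all the $x_i$
defines a holomorphic section of $\cL$, and is therefore zero. So the matrix $e(y)=(s_j(x_i))$, written in unit frames,
is invertible. Put
\[
Y_1=e^*\diag\Big(\frac{h}{|d\phi|^2}(x_i)\Big)e,\qquad Y_2=e^*\diag\Big(\frac1{h(x_i)}\Big)e .
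\]
These matrices do not depend on the frames or on the ordering of the $x_i$. They are smooth and positive definite
away from the branch values. The singular values of $Y_1^{1/2}Y_2^{-1/2}$ are the numbers $(h/|d\phi|)(x_i)$, so
\[
\int_S\|Y_1^{1/2}Y_2^{-1/2}\|_1=\int_\Si h\,|d\phi| .
\]

For $\xi\in C^\infty(S,\cL_0\otimes\bC^d)$, apply (\ref{eqn:gap}) to $s=\sum_js_j\otimes\phi^*\xi_j$ and change variables.
This gives
\[
\ell(h)^2\int_S\inn{Y_1\xi}\xi\le\int_S\inn{Y_2\na''\xi}{\na''\xi} .
\]
Let $0\le\chi\le1$ be a smooth function vanishing near the branch values, and put $U=\chi Y_1^{1/2}$ and $V=\chi Y_2^{-1/2}$.
Taking $\xi=GVb$ with $b$ smooth shows that $\ell(h)\|UGV\|\le1$. Apply Theorem \ref{thm:matrix} to $U+\ep$ and $V+\ep$.
Then let $\ep\to0$, and finally let $\chi\uparrow1$.
\end{proof}

\subsection{An extremal problem along inverse mean curvature flow}\label{sec:extremal}

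Let $S_t$ be the flow with outward speed $1/H_0$ and $S_0=S$. By Urbas \cite{Ur}, it exists for all $t\ge0$,
each $S_t$ has $K>0$, and $e^{-t/2}S_t$ converges smoothly to a round sphere.
Choose a smooth family of conformal parametrizations $S^2\to S_t$, and write $\gamma_t=w_t^2\gamma_{S^2}$ and
$\zeta=\pa_t\log w_t$. Then, for some vector field $X_t$,
\begin{equation}\label{eqn:flow}
\zeta\gamma_t=\frac A{H_0}+\mathrm{Lie}_{X_t}\gamma_t,\qquad
\frac d{dt}\int_{S_t}H_0=2\int_{S_t}\frac K{H_0} .
\end{equation}

We identify a pair $(U,V)$ on $S^2$ with the pair $w_t^{-1/2}(U,V)$ on $S_t$. This preserves $\|UGV\|$. Define
\[
\Lambda(t)=\sup\Big\{\int_{S_t}\|UV\|_1\ :\ \|UGV\|=1\Big\}.
\]
By Lemma \ref{thm:round}, for \emph{any} conformal parametrization of $S_t$, with factor $w$,
\begin{equation}\label{eqn:crude}
\Lambda(t)\le4\pi d\max w .
\end{equation}

\begin{pro}\label{thm:monotone}
The function $\Lambda(t)-\frac d2\int_{S_t}H_0$ is nondecreasing.
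\end{pro}

The proof ends in Section \ref{sec:monotone}. It is enough to compare time $0$ with a time $t_1>0$.
Fix $c_0\ge1$ with $c_0\ge2\zeta$ on $[0,t_1]$. For small $\delta>0$ put $\delta_t=\delta e^{-c_0t}$, and define
\[
\Phi=\Phi^0+\delta_t\Phi^1,\qquad\Phi^0(h)=h-\tfrac\delta2h^2,\qquad\Phi^1(h)=\log h-\delta h
\]
for $0<h\le1/\delta$. Extend these functions by constants for $h\ge1/\delta$. Then $\Phi$ is $C^1$, and
\[
\Phi'(h)=(1-\delta h)_+(1+\delta_t/h) .
\]
The function $m(h)=h\Phi'(h)$ is bounded. Also $\Phi'$ is a decreasing bijection from $(0,1/\delta]$ onto $[0,\infty)$,
and we denote its inverse by $\hh$.

For a pair $(U,V)$ on $S_t$, let $h_1,\dots,h_d$ be the singular values of $UV/\|UGV\|$. Set
\[
\cJ_t(U,V)=\int_{S_t}\sum_i\Phi(h_i),\qquad\Lambda_\delta(t)=\sup\cJ_t .
\]
We have $\Phi(h)\le(1+\delta)h$, and $\Phi(h)\to h$ locally uniformly as $\delta\to0$. Hence
\begin{equation}\label{eqn:ends}
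\Lambda_\delta(t)\le(1+\delta)\Lambda(t),\qquad\liminf_{\delta\to0}\Lambda_\delta(0)\ge\Lambda(0).
\end{equation}
For a fixed pair on $S^2$ we have $\pa_th_i=-\zeta h_i$, so
\begin{equation}\label{eqn:dJ}
\pa_t\cJ_t=\int_{S_t}\sum_i\big[\zeta(2\Phi-m)-c_0\delta_t\Phi^1\big](h_i).
\end{equation}

The function $\Phi^0$ is bounded, $\Phi^1$ is bounded above, and $m$ is Lipschitz in $\log h$.
It follows that $|\pa_t\cJ_t|+|\pa_t^2\cJ_t|\le C_\delta(1+|\cJ_t|)$. So the functions $t\mapsto\cJ_t$, for pairs
which nearly maximize at some time, are uniformly bounded in $C^{1,1}[0,t_1]$.
Thus $\Lambda_\delta$ is Lipschitz. At each $t$ where it is differentiable,
\begin{equation}\label{eqn:envelope}
\Lambda_\delta'(t)\ge\limsup_{n\to\infty}\pa_t\cJ_t(U_n,V_n)
\end{equation}
for every maximizing sequence $(U_n,V_n)$ of $\cJ_t$.

In the next three subsections $\delta$ and $t$ are fixed, and we work on $S_t$.

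\subsection{Almost maximizing weights}

\begin{lm}\label{thm:ekeland}
There is a maximizing sequence $(U,V)=(U_n,V_n)$, bounded in $L^2$, with $\|UGV\|=1$ and the following property.
There are $d\times k_n$ matrices $a$ and $b$, with entries in $\cL_0$ and $\bar\cL_0$, such that
\begin{equation}\label{eqn:singular}
UGVb=a,\qquad V^*G^*U^*a=b,
\end{equation}
and, as $n\to\infty$,
\begin{equation}\label{eqn:EL}
U^{-1}aa^*U-N\to0,\qquad Vbb^*V^{-1}-N\to0\qquad\text{in }L^1 .
\end{equation}
Here $Z=UV$ and $N=U^{-1}m(|Z^*|)U=Vm(|Z|)V^{-1}$.
\end{lm}

\begin{proof}
Give the space of continuous pairs the uniform distance, using the left invariant Hilbert--Schmidt metric of
$GL(d,\bC)$ for $U$ and the right invariant one for $V$. This space is complete, and $\cJ_t$ is continuous and bounded above.
Start from a pair which is balanced on $S^2$ and has $\cJ_t\ge\Lambda_\delta(t)-\ep^2$.
Ekeland's principle \cite{Ek} gives a pair $(U,V)$ within distance $\ep$ of it, with no smaller value, such that
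\[
\cJ_t\le\cJ_t(U,V)+\ep\operatorname{dist}(\,\cdot\,,(U,V)).
\]
The matrices $\cU$ and $\cV$ have changed by a relative amount $O(\ep)$ in norm. So for small $\ep$ we still have
$\max(\|\cU\|,\|\cV\|)\le2\|\cU^{1/2}\cV^{1/2}\|$. Multiply $U$ and $V$ by a common constant to make $\|UGV\|=1$.
Then (\ref{eqn:round}) gives the $L^2$ bound.

Consider the variation $(U(1+s\xi),(1+s\eta)V)$, with $\xi,\eta$ continuous. At $s=0$, the derivative of
$\tr\Phi(|Z|)$ is $\re\tr((\xi+\eta)N)$. Since $UGV$ is compact, the right derivative of its norm is the maximum of
\[
\re\int\tr(\xi\,U^{-1}aa^*U)+\tr(\eta\,Vbb^*V^{-1})
\]
over column solutions $(a,b)$ of (\ref{eqn:singular}) with $\|a\|_{L^2}=1$.
The right derivative of $\cJ_t$ is therefore
\[
\min_{(a,b)}\ \re\int\tr\xi(N-U^{-1}aa^*U)+\tr\eta(N-Vbb^*V^{-1}),
\]
where $(a,b)$ now ranges over matrix solutions of (\ref{eqn:singular}) with $\int\|a\|_2^2=\int\tr N$.
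This derivative is at most $\ep$ whenever $\|\xi\|_2,\|\eta\|_2\le1$ pointwise.

The pairs $(aa^*,bb^*)$ form a compact convex subset of a finite dimensional space. By the minimax theorem,
a single $(a,b)$ works for all such $\xi$ and $\eta$. The two $L^1$ norms in (\ref{eqn:EL}) are then at most $\ep$.
Take $\ep=1/n$.
\end{proof}

\subsection{The limiting one-form}

Let $\mathcal H$ be the Hilbert space of Hilbert--Schmidt operators on $l^2$.

\begin{lm}\label{thm:limit}
Let $\delta$ be small, depending only on $S$, $d$ and $t_1$. There is $\om\in W^{1,4}(S_t,\cL_0^2\otimes\mathcal H)$
with the following properties.
\begin{enumerate}
\item[(i)] At each point $\om=\sum_{i=1}^d\rho_i\,e_i^-(e_i^+)^*$, where $\rho_i\ge0$ and the $2d$ vectors $e_i^\pm$ are orthonormal.
\item[(ii)] With $h_i=\hh(\rho_i)$, almost everywhere
\begin{equation}\label{eqn:omega}
\na''\om=\sum_i\rho_ih_i\big(e_i^-(e_i^-)^*-e_i^+(e_i^+)^*\big).
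\end{equation}
\item[(iii)] Let $h_i^n$ be the suitably ordered singular values of $U_nV_n$. Along a subsequence,
$\min(h_i^n,1/\delta)\to h_i$ almost everywhere. In particular $\int\sum_ih_i\le\Lambda(t)$.
\item[(iv)] All the $\rho_i$ are positive outside a finite set.
\end{enumerate}
\end{lm}

\begin{proof}
\emph{Two identities.} Put $\Psi_+=GVb=U^{-1}a$ and $\Psi_-=G^*U^*a=(V^*)^{-1}b$. These lie in $W^{1,4}$ and satisfy
$\na''\Psi_+=Vb$ and $\na'\Psi_-=-U^*a$. Define matrix valued sections of $\cL_0^2$ by
\[
\om_n=\Psi_-^*\Psi_+=b^*Z^{-1}a,\qquad j_n=\Psi_+\Psi_-^*=U^{-1}ab^*V^{-1}.
\]
Then
\begin{equation}\label{eqn:two}
\na''\om_n=b^*b-a^*a,\qquad\na''j_n=Vbb^*V^{-1}-U^{-1}aa^*U .
\end{equation}
The sphere has no holomorphic $1$-forms. So $\na''$ on $\cL_0^2$ has a left inverse which is bounded on $L^1$ and from
$L^4$ to $W^{1,4}$. These bounds also hold for sections with values in a Hilbert space.
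In particular (\ref{eqn:EL}) gives $j_n\to0$ in $L^1$.

\emph{The algebraic relations.} Since $\cJ_t(U_n,V_n)$ is bounded below, $\int\sum_i|\Phi^1(h_i^n)|$ is bounded.
So $Z^{-1}$ is bounded in measure. The same holds for $U$ and $V$, and hence for $U^{-1}=VZ^{-1}$ and $V^{-1}=Z^{-1}U$.
Therefore
\begin{equation}\label{eqn:defect}
aa^*-m(|Z^*|)\to0,\qquad bb^*-m(|Z|)\to0,\qquad ab^*\to0\qquad\text{in measure}.
\end{equation}
Suppose that these three expressions vanish exactly at a point. The singular value decomposition of $Z$ then shows
that $b^*Z^{-1}a$ has the form (i), with $\rho_i=\Phi'(h_i^n)$. It also shows that $b^*b-a^*a$ is the right side of
(\ref{eqn:omega}). That right side is a continuous function of $\om$, namely $\Theta(|\om^*|)-\Theta(|\om|)$ with
$\Theta(\rho)=\rho\,\hh(\rho)$.

Outside sets of arbitrarily small measure, $Z$ stays in a compact subset of $GL(d,\bC)$. At each point the rows of
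$a$ and $b$ span a space of dimension at most $2d$. By finite dimensional compactness and (\ref{eqn:defect}), the relations
just described hold for $\om_n$ up to errors which tend to zero in measure.

\emph{Compactness.} Taking traces in (\ref{eqn:EL}) shows that $\|a\|_2^2$ and $\|b\|_2^2$ differ from the
uniformly bounded function $\tr N$ by $o(1)$ in $L^1$. By (\ref{eqn:two}), $\na''\om_n$ is then the sum of a uniformly bounded
section and one tending to zero in $L^1$. So $\om_n-\tilde\om_n\to0$ in $L^1$ for some $\tilde\om_n$ which are bounded
in $W^{1,4}$, and hence equicontinuous.

Each $\om_n$ has rank at most $d$. So the distance from $\tilde\om_n$ to the matrices of rank at most $d$ tends to zero
in $L^1$, and then uniformly. Fix a dense sequence of points $x_1,x_2,\dots$, and at each $x_r$ choose a best such approximation of
$\tilde\om_n(x_r)$. Embed $\bC^{k_n}$ isometrically in $l^2$ so that, for every $r$, the ranges of this approximation and of its
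adjoint lie in the first $2dr$ coordinates. Then $(\tilde\om_n(x_r))_n$ is precompact in $\mathcal H$ for every $r$.

By the Arzel\`a--Ascoli theorem, a subsequence of $\tilde\om_n$ converges uniformly to some $\om\in W^{1,4}$. Thus $\om_n\to\om$ in $L^1$.
Since $\na''\om_n$ is equi-integrable, the relations above pass to the limit. This proves (i)--(iii).

\emph{The rank.} Equation (\ref{eqn:omega}) says that $\na''\om=[\om,\sum_{\rho_i>0}h_ie_i^+(e_i^-)^*]$.
In a local holomorphic frame it reads $\bar\pa\om=[\om,B]$, with $B$ bounded and measurable.
On a small disc, a contraction argument gives an invertible solution $Q$ of $\bar\pa Q=QB$, and then $Q\om Q^{-1}$ is holomorphic.
So the rank of $\om$ is constant outside a finite set. If it were less than $d$, then $\sum_ih_i\ge1/\delta$ everywhere.
For small $\delta$ this contradicts (iii) and (\ref{eqn:crude}).
\end{proof}

\subsection{The Gauss inequality and the Codazzi equation}

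As $\om$ is bounded, the $h_i$ are bounded away from zero. Outside the finite set in (iv), define
\[
F=\sum_ih_i^{-1}e_i^-(e_i^+)^*,\qquad\Gamma=\sum_i\big(e_i^-(e_i^-)^*-e_i^+(e_i^+)^*\big),\qquad
q=\tfrac12\tr(\Gamma\,\na'\om),
\]
\[
s_+=\sum_i\rho_ih_i,\qquad s_-=\sum_i\frac{\rho_i}{h_i},\qquad\sigma=2\sum_i\Phi(h_i)-s_+ .
\]
By functional calculus, $F$ and $\Gamma$ are smooth, unitarily equivariant functions of $\om$ near operators of rank $d$.
They are bounded, and locally in $W^{1,4}$ outside the finite set. The quadratic differential $q$ lies in $L^4(S_t)$.

\begin{lm}\label{thm:gauss}
We have
\begin{equation}\label{eqn:gauss}
\int_{S_t}\Big(\frac{|q|^2}{s_+}-s_++Ks_-\Big)\le0
\end{equation}
and, in the sense of distributions on $S_t$,
\begin{equation}\label{eqn:codazzi}
\na''q=\na'\sigma .
\end{equation}
\end{lm}

\begin{proof}
At almost every point $\om$ is differentiable and has rank $d$. Fix such a point, and write $l^2=E_+\oplus E_-\oplus E_0$,
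where $E_\pm$ is spanned by the $e_i^\pm$. A subscript such as $-+$ denotes the block from $E_+$ to $E_-$.
Thus the only nonzero block of $\om$ is $\om_{-+}=\rho=\diag(\rho_i)$.

A derivative $\dot\om$ of $\om$ maps $\ker\om$ into $E_-$, because the rank is locally constant.
It anticommutes with $\om$, because $\om^2=0$. So its only possible nonzero blocks are $-+$, $++$, $--$, $0+$ and $-0$,
and $\rho\,\dot\om_{++}+\dot\om_{--}\rho=0$. We can therefore write
\[
\na_r\om=\alpha_r+[\Xi_r,\om]\qquad(r=1,2),
\]
where $\alpha_r$ has only a $-+$ block, and $\Xi_r$ is skew-Hermitian with zero diagonal blocks.
Indeed, the nonzero blocks of $[\Xi,\om]$ are
\begin{equation}\label{eqn:blocks}
{+}{+}:\ \Xi_{+-}\rho,\qquad{-}{-}:\ -\rho\,\Xi_{+-},\qquad0{+}:\ \Xi_{0-}\rho,\qquad{-}0:\ -\rho\,\Xi_{+0}.
\end{equation}
Put $\Xi'=\Xi_1-i\Xi_2$ and $\Xi''=\Xi_1+i\Xi_2$. Then (\ref{eqn:omega}) is equivalent to
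\begin{equation}\label{eqn:components}
\alpha_2=i\alpha_1,\qquad\Xi''_{+-}=-\diag(h_i),\qquad\Xi''_{0-}=0,\qquad\Xi''_{+0}=0 .
\end{equation}
With $\beta=-\Xi'_{+-}$, we have $q=\sum_i\rho_i\beta_{ii}$.

\emph{Proof of (\ref{eqn:gauss}).} By equivariance, $\na_rF=dF(\alpha_r)+[\Xi_r,F]$.
On $\mathrm{Hom}(E_+,E_-)$, the map $F$ is the gradient of $\om\mapsto\sum_i\int_0^{\rho_i}1/\hh$.
This function is convex, because $1/\hh$ is positive and increasing.
Hence the $-+$ block contributes
\[
2\re\inn{dF(\alpha_1)}{\alpha_1}+2\re\inn{dF(i\alpha_1)}{i\alpha_1}\ge0
\]
to $\re\inn{\na'F}{\na'\om}$. By (\ref{eqn:blocks}), the blocks $0+$ and $-0$ also contribute nonnegative terms. Therefore
\[
\re\inn{\na'F}{\na'\om}\ge\sum_{i,j}\Big(\frac{\rho_i}{h_i}+\frac{\rho_j}{h_j}\Big)|\beta_{ij}|^2
\ge2\sum_i\frac{\rho_i}{h_i}|\beta_{ii}|^2\ge\frac{2|q|^2}{s_+}.
\]
We also have $\re\inn{\na''F}{\na''\om}=2s_+$ by (\ref{eqn:components}), and $\inn F\om=s_-$.

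Let $0\le\chi\le1$ be a smooth cutoff vanishing near the finite set. By (\ref{eqn:comm}),
\[
\re\int\inn{\na'(\chi F)}{\na'\om}-\inn{\na''(\chi F)}{\na''\om}+2K\chi\inn F\om=0 .
\]
We can let $\chi\to1$ with $\|d\chi\|_{L^{4/3}}\to0$. The terms containing $d\chi$ then tend to zero, since $F$ is bounded
and $\na\om\in L^4$. Fatou's lemma gives (\ref{eqn:gauss}).

\emph{Proof of (\ref{eqn:codazzi}).} We have $\frac12\tr(\Gamma\na''\om)=s_+$ and $\tr(\Gamma\om)=0$.
So (\ref{eqn:comm}) gives, as distributions outside the finite set,
\[
\na''q-\na's_+=\tfrac12\tr\big(\na''\Gamma\,\na'\om-\na'\Gamma\,\na''\om\big).
\]
Now $\na_r\Gamma=[\Xi_r,\Gamma]$ has zero diagonal blocks, while $\na''\om$ is block diagonal.
So the second product has zero trace. By (\ref{eqn:components}), the blocks $+0$ and $0-$ of $\na''\Gamma$ vanish,
and its block $+-$ is $-2\diag(h_i)$. Since $(\na'\om)_{-+}=2\alpha_1$, we obtain
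\[
\na''q-\na's_+=-2\sum_ih_i(\alpha_1)_{ii}.
\]

The function $\rho\mapsto\rho\,\hh(\rho)-\Phi(\hh(\rho))$ has derivative $\hh$. Hence
$\na_r\big(s_+-\sum_i\Phi(h_i)\big)=\re\sum_ih_i(\alpha_r)_{ii}$. As $\alpha_2=i\alpha_1$, this means that
\[
\na'\Big(s_+-\sum_i\Phi(h_i)\Big)=\sum_ih_i(\alpha_1)_{ii}.
\]
The last two displays give (\ref{eqn:codazzi}) outside the finite set. Since $q$ and $\sigma$ lie in $L^4$,
the same cutoffs extend it to $S_t$.
\end{proof}

\subsection{Proof of Proposition \ref{thm:monotone}}\label{sec:monotone}

Equation (\ref{eqn:codazzi}) says that the symmetric tensor
\[
T=\begin{pmatrix}\sigma-\re q&\im q\\ \im q&\sigma+\re q\end{pmatrix}
\]
is divergence free. Pair it with the first identity of (\ref{eqn:flow}) and integrate.
The principal curvatures of $S_t$ differ by $(H_0^2-4K)^{1/2}$, so
\begin{align*}
2\int\sigma\zeta=\int\frac{\inn TA}{H_0}
&\ge\int\Big(\sigma-|q|\sqrt{1-4K/H_0^2}\Big)\\
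&\ge\int\Big(\sigma-\frac{|q|^2}{2s_+}-\frac{s_+}2+\frac{2Ks_+}{H_0^2}\Big)\\
&\ge\int\Big(\sigma-s_++\frac K2\Big(s_-+\frac{4s_+}{H_0^2}\Big)\Big),
\end{align*}
where the last step is (\ref{eqn:gauss}). Next, $K>0$ and $s_-+4s_+/H_0^2\ge4\sum_i\rho_i/H_0$. Also
\[
\rho_i\ge1-\delta h_i,\qquad\sigma-s_+=\sum_i\big(\delta h_i^2+2\delta_t(\log h_i-1)\big).
\]
Completing the square in $h_i$, we find that
\begin{equation}\label{eqn:growth}
\int\sigma\zeta\ge\int\sum_i\Big(\frac K{H_0}-\frac\delta2\frac{K^2}{H_0^2}+\delta_t(\log h_i-1)\Big).
\end{equation}

The integrand in (\ref{eqn:dJ}) is bounded below, because $2\zeta\le c_0$ and $\Phi^1$ is bounded above.
So (\ref{eqn:envelope}), Lemma \ref{thm:limit}(iii) and Fatou's lemma give
\[
\Lambda_\delta'(t)\ge\int\Big(\sigma\zeta-c_0\delta_t\sum_i\log h_i\Big).
\]
Combine this with (\ref{eqn:growth}), and use $c_0\ge1$ and $\int\sum_i\log h_i\le\int\sum_ih_i\le\Lambda(t)$. The result is
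\[
\Lambda_\delta'(t)\ge d\int_{S_t}\frac K{H_0}-C\delta\qquad\text{for almost every }t\in[0,t_1],
\]
with $C$ independent of $\delta$. Integrate in $t$ and let $\delta\to0$. By (\ref{eqn:flow}) and (\ref{eqn:ends}),
the proposition follows. \qed

\subsection{Proof of Theorem \ref{thm:matrix}}

Let $\mathring A$ be the trace free part of $A$, and put $y(t)=\int_{S_t}|\mathring A|^2=\frac12\int_{S_t}H_0^2-8\pi$.
The evolution equation $\pa_tH_0=-\Delta(1/H_0)-|A|^2/H_0$ gives
\[
y'=-y-\int\frac{|\na H_0|^2}{H_0^2}.
\]
The Hopf differential $q_0$ of $S_t$ satisfies $|q_0|^2=\frac12|\mathring A|^2$ and $\na''q_0=\frac12\na'H_0$.
So (\ref{eqn:comm}) with $k=2$ gives $\int|\na H_0|^2\ge8\int K|\mathring A|^2$.
For large $t$ the surface is nearly round, and $8\min K\ge\max H_0^2$. Then $y'\le-2y$, so $y=O(e^{-2t})$.

The area radius of $S_t$ is $r=r_0e^{t/2}$. De Lellis and M\"uller \cite{DM} proved that, when $y$ is small, there is a
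conformal parametrization whose factor satisfies $|w/r-1|\le C\sqrt y$, with $C$ universal.
By Proposition \ref{thm:monotone}, (\ref{eqn:crude}) and Minkowski's inequality $\int_{S_t}H_0\ge8\pi r$,
\[
\Lambda(0)-\frac d2\int_SH_0\le\Lambda(t)-\frac d2\int_{S_t}H_0\le4\pi dCr\sqrt y=O(e^{-t/2}).
\]
Letting $t\to\infty$ proves the theorem. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:positive}}

Let $h=\frac12|\vH|$. Propositions \ref{thm:gap} and \ref{thm:cover} give (\ref{eqn:main}).
Summing Proposition \ref{thm:cover} over a family as in (\ref{eqn:M}) gives
\[
\ell(h)\int_\Si|\vH|\le\cM(\Si).
\]
Thus $E(\Si)\ge0$, and $E(\Si)=0$ forces $\ell(h)=1$. The equality case of Proposition \ref{thm:gap} now proves
Theorem \ref{thm:positive}.

Suppose that equality holds in (\ref{eqn:main}). Again $\ell(h)=1$, so $\pa\Om=\Si$ and all solutions of
$D\varphi=h\varphi$ have constant length. Let $\xi$ be a smooth function with $\int_\Si\xi=0$.
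Then $\int\xi|\varphi|^2=0$ for all these solutions, and first order perturbation theory gives $\ell(h+s\xi)=1+o(s)$.
Proposition \ref{thm:cover}, applied to $h+s\xi$ for both signs of $s$, now forces $\int_\Si\xi\,|d\phi|=0$.

Hence $|d\phi|$ is constant. So $\phi$ is an unbranched covering of a sphere, and is an isometry up to a constant factor.
Thus $\pa\Om$ is connected, has positive Gaussian curvature and has zero Liu--Yau mass.
By the rigidity statement of \cite[Theorem 1]{LY}, in the form given in \cite[Theorem 1.1]{Ch}, $(\Om,g,p)$ is a graph in
$\bR^{3,1}$ over the convex body bounded by the Weyl embedding, with constant boundary values.

Conversely, for such a graph $|\vH|$ is the Euclidean mean curvature of the boundary, and equality holds. \qed

\subsection{Proof of Proposition \ref{thm:sharp}}

Fix a conformal map $z:S\to\bC\cup\{\infty\}$ of degree one, and distinct points $y_1,\dots,y_{d-1}\in S$ at which $z$ is finite.
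Take disjoint translates $S^1,\dots,S^d$ of $S$. Join $S^i$ to $S^{i+1}$ by a thin tube, attached at the point $y_i$ of each.
By \cite{LM}, this can be done keeping $H>0$, and changing the $S^i$ only within distance $1/n$ of the points of attachment.
The result is a sphere $\Si_n$ bounding a mean convex domain.

Let $z^n_i:\Si_n\to\bC\cup\{\infty\}$ be the conformal diffeomorphism which agrees with $z$ at three fixed points of $S^i$.
We choose these points away from the tubes, with the pole of $z$ among them.
By normality of univalent maps, $z_i^n\to z$ locally uniformly on $S^i$ minus the points of attachment.
Consequently $z_i^n\to z(y_i)$ on $S^j$ for $j>i$, and $z_i^n\to z(y_{i-1})$ on $S^j$ for $j<i$. Put
\[
\phi_n=z^{-1}\Big(\sum_{i=1}^dz_i^n-\sum_{i=1}^{d-1}z(y_i)\Big).
\]
The function in parentheses has $d$ simple poles, so $\phi_n$ has degree $d$. Moreover $\phi_n$ converges smoothly to the
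identity on compact subsets of each punctured $S^i$. Fatou's lemma gives
\[
\liminf_{n\to\infty}\int_{\Si_n}H\,|d\phi_n|\ge d\int_SH_0,
\]
as required. \qed

\end{document}
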